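# The integral mirror theorem for flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chow proved that the equivariant quantum $D_\hbar$-module of a flag variety $G/P$ is isomorphic to the Brieskorn lattice of Rietsch's mirror. We prove that this isomorphism also identifies the integral structures and the pairings. The equivariant $K$-group, embedded by the Gamma class, corresponds to the lattice of Lefschetz thimbles. The Euler form corresponds to the intersection form, and the Poincaré pairing to the higher residue pairing. This proves the mirror-symmetric Gamma conjecture for every $G/P$. We deduce the $K$-theoretic form of Gamma conjecture II for every $G/P$, including those whose small quantum cohomology is not semisimple.

## 1. Introduction

Let $Y=G/P$, where $G$ is a complex simple group and $P\ne G$ is parabolic. Put $n=\dim Y$ and $N=\dim H^*(Y)$.

### 1.1. Previous results

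- Chow [C1] constructed an isomorphism $\Phi$ of complex $D_\hbar$-modules from the Brieskorn lattice of Rietsch's mirror [R] to the equivariant small quantum cohomology of $Y$. The minuscule case is due to Lam and Templier [LT].
- Chow [C2] proved that one cycle, the totally positive part of the mirror, corresponds to the Gamma class of $Y$. He deduced Gamma conjecture I.
- Hinault, Li, Yu, Zhang and Zhang [HLYZZ] extended $\Phi$ formally to big quantum cohomology. They left open its compatibility with pairings.
- Li, Liu, Yu and Zhang [LLYZ] proved that the big quantum cohomology of $Y$ converges and is generically semisimple.

The mirror-symmetric Gamma conjecture of Iritani [I1] and Katzarkov–Kontsevich–Pantev [KKP] predicts that the whole lattice of integral cycles corresponds to $K(Y)$. Iritani proved it for toric Fano manifolds and obtained the $K$-theoretic form of Gamma conjecture II for them. For general $G/P$, to my knowledge, only the single vector treated in [C2] had been matched. Among flag varieties, Gamma conjecture II is known for special families such as Grassmannians [GGI], quadrics [HK] and point–hyperplane flags [HKLS].

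### 1.2. Notation

Let $T$ be a maximal torus of the **adjoint** group, with Lie algebra $\mathfrak t$. Its character lattice is the root lattice $Q$. Put $R=\mathbb Z[Q]=K_T(\mathrm{pt})$, where $c_1^T(e^\lambda)=\lambda$ and $\overline{e^\lambda}=e^{-\lambda}$. A point $s\in\mathfrak t$ makes $\mathbb C$ an $R$-algebra $\mathbb C_s$ by $e^\lambda\mapsto e^{2\pi i\lambda(s)}$. We write the equivariant parameter $h\in\mathfrak t$ and Chow's parameter $\hbar$ as
$$h=sz,\qquad \hbar=-z .$$
The quantum parameters are $q=(q_1,\dots,q_r)$. Let $\mathcal M\cong\mathbb C^{r+1}$ be the space of $(\log q,\log z)$.

**A-side.** Let $\sigma_v\in H^{2\ell(v)}_T(Y)$ be the Schubert basis and $(\ ,\ )$ the Poincaré pairing. Let $H_i$ be the equivariant Chern classes of the fundamental line bundles, so that $c_1:=c_1^T(TY)=\sum d_iH_i$. Givental's fundamental solution is
$$S=\Big(1-\sum_{d\neq0}q^d\,\mathrm{ev}_{2*}\frac{\mathrm{ev}_1^*(\cdot)}{z+\psi_1}\Big)\circ\prod_i q_i^{-H_i/z},$$
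where the push-forward is from $\overline M_{0,2}(Y,d)$. Let $\delta_j$ be the Chern roots of $TY$. For $E\in K_T(Y)$ with Chern roots $\epsilon_k$, put $\mathrm{Ch}(E)=\sum_k e^{2\pi i\epsilon_k/z}$ and
$$\mathcal Z_E=z^n\,S\Big(z^{c_1/z}\prod_j\Gamma(1+\delta_j/z)\,\mathrm{Ch}(E)\Big).$$
Up to normalization, this is the equivariant Gamma framing of [I1, CIJ]. At $s=0$, $(2\pi z)^{-n/2}\mathcal Z_E$ is the flat section used in [GGI]. The Euler form is $\chi(E,E')=\sum(-1)^k[\mathrm{Ext}^k(E,E')]\in R$.

**B-side.** Rietsch's mirror consists of a smooth affine $n$-fold $X$ with a volume form $\omega$, a family of regular functions $f=f_q$ on $X$, and a map $p:X\times(\mathbb C^*)^r\to T^\vee$. Here $\mathrm{Lie}\,T^\vee=\mathfrak t^*$.

For fixed $q$, $X$ is the intersection of a Borel subgroup of $G^\vee$ with a double coset of a unipotent subgroup, and $p$ is the projection from the Borel subgroup to $T^\vee$. The double coset is an affine space, so it lifts to the simply connected cover of $G^\vee$. Hence the monodromy of $\log p$ on $X$ lies in $2\pi iQ$.

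Let $\widetilde X\to X$ be the resulting $Q$-covering. The deck transformation $e^\lambda$ adds $2\pi i\lambda$ to $\log p$. Put $p^s=e^{\langle s,\log p\rangle}$, and define the $R$-module
$$\Lambda(q,z)=H_n\big(\widetilde X,\{\mathrm{Re}(f_q/z)\gg0\};\mathbb Z\big).$$
Let $\phi_\alpha=\phi_\alpha(z)$ be an algebraic $n$-form representing $\Phi^{-1}(\alpha)$. The period $\mathcal P_a$ of $a\in\Lambda(q,z)$ is defined by
$$(\alpha,\mathcal P_a)=\int_a e^{-f/z}p^s\phi_\alpha .$$
For $a\in\Lambda(q,-z)$ and $b\in\Lambda(q,z)$, intersection numbers in $\widetilde X$ give
$$\langle a,b\rangle=(-1)^{n(n-1)/2}\sum_{\lambda\in Q}(e^\lambda a\cdot b)\,e^\lambda\in R .$$

### 1.3. New results

**Theorem A (integral structure).** *The modules $\Lambda(q,z)$ are free of rank $N$ and form a local system. Let $\Lambda$ be its module of sections over $\mathcal M$, and put $[a,b)=\langle a(e^{-\pi i}z),b(z)\rangle$. There is a unique $R$-linear isomorphism*
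$$\iota:K_T(Y)\xrightarrow{\ \sim\ }\Lambda\qquad\text{with}\qquad \mathcal P_{\iota E}=\mathcal Z_E .$$
*It satisfies $[\iota E,\iota E')=\chi(E,E')$. At every point of $\mathcal M$ it induces an isometry*
$$K(Y)\cong H_n\big(X,\{\mathrm{Re}(f_q/z)\gg0\};\mathbb Z\big).$$

Put $F=f_q-\langle h,\log p\rangle$. At a nondegenerate critical point $x$ of $F$, stationary phase defines a series $A_x(\alpha;z)\in\mathbb C[[z]]$, up to an overall sign:
$$\int e^{-F/z}\phi_\alpha(z)\sim(2\pi z)^{n/2}e^{-F(x)/z}A_x(\alpha;z).$$

**Theorem B (pairing).** *Suppose all critical points of $F$ are nondegenerate; for each $q$ this holds for general $h$. Then*
$$\sum_x A_x(\alpha;z)\,A_x(\alpha';-z)=(\alpha,\alpha').$$
*In particular,*
$$\int_Y\alpha\cup\alpha'=\sum_x\frac{\alpha(x)\,\alpha'(x)}{\mathrm{Hess}_\omega F(x)},$$
*where $\alpha$ and $\alpha'$ are regarded as elements of the Jacobi ring.*

The left side of the first formula is K. Saito's higher residue pairing, in the form given in [P, CCIT].

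In the next two theorems $s=0$. A phase $\theta$ is *admissible* if $e^{i\theta}$ is not parallel to a nonzero difference of eigenvalues of quantum multiplication by the Euler field. In small quantum cohomology this operator is $c_1\star$.

**Theorem C (Stokes structure).** *For every $q$ and every admissible $\theta$, there is a decomposition $K(Y)=\bigoplus_xK_x$, indexed by the critical points of $f_q$, with the following properties.*

1. *$(K_x,\chi)$ is the Milnor lattice of $(f_q,x)$ with its Seifert form.*
2. *$\chi(K_x,K_{x'})=0$ if $x\ne x'$ and $\mathrm{Im}(e^{-i\theta}f(x))\le\mathrm{Im}(e^{-i\theta}f(x'))$.*
3. *For $E\in K_x$, $e^{f(x)/z}\mathcal Z_E$ is bounded as $z\to0$ in a sector $|\arg z-\theta|<\pi/2+\varepsilon$.*

**Theorem D ($K$-theoretic Gamma conjecture II).** *Let $\tau$ be a semisimple point of the big quantum cohomology of $Y$, with normalized idempotents $\Psi_j$ and Euler eigenvalues $u_j$. Let $\theta$ be admissible, and order the $u_j$ by decreasing $\mathrm{Im}(e^{-i\theta}u_j)$. Then $K(Y)$ has a $\mathbb Z$-basis $E_1,\dots,E_N$ such that*
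$$(2\pi z)^{-n/2}e^{u_j/z}\,\mathcal Z_{E_j}(\tau,z)\longrightarrow\Psi_j\qquad\big(z\to0,\ |\arg z-\theta|<\pi/2+\varepsilon\big).$$
*The matrix $\big(\chi(E_j,E_k)\big)$ is upper unitriangular, and it is the Stokes matrix.*

The full Gamma conjecture II also asks that the $E_j$ be classes of a full exceptional collection in $D^b(Y)$. We do not prove that.

### 1.4. Method

As in Iritani's toric proof [I1], we start from the positive cycle, apply monodromy, and finish with unimodularity. Three ingredients of that proof are not available here: tameness of $f$, generation of $K(Y)$ by line bundles, and a prior identification of the pairings.

We replace tameness by a rank count. For generation, we use the fact that one ample line bundle generates after equivariant localization; the cohomological version of this idea is central to [HLYZZ]. We then remove the denominators one prime divisor of $\operatorname{Spec}R$ at a time. The pairing is determined by its symmetry and a single intersection number.

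## 2. Results used

Theorems A–C use the preprints [C1, C2] and classical results, in the forms below. Theorem D also uses (F6) in §7.

**(F1) The $D_\hbar$-module mirror theorem** [C1, Theorem 1.2, Lemmas 4.5 and 4.6]. The map $\Phi$ is an isomorphism
$$\frac{\Omega^n(X)[q^{\pm1},h,\hbar]}{(\hbar d+dF\wedge)\,\Omega^{n-1}(X)[q^{\pm1},h,\hbar]}\ \xrightarrow{\ \sim\ }\ H_T^*(Y)[q^{\pm1},\hbar]$$
with $\Phi[\omega]=1$. It carries $\hbar q_i\partial_{q_i}+q_i\partial_{q_i}F$ to $\hbar q_i\partial_{q_i}+H_i\star$. At $\hbar=0$ it is a ring isomorphism from the Jacobi ring to quantum cohomology.

It is also graded. Here $h$ and $\hbar$ have weight $1$, and forms are graded by a $\mathbb C^*$-action for which $f,p,q_i$ have weights $1,0,d_i$.

Choose the $\phi_{\sigma_v}$ homogeneous, extend linearly, and put $\varpi_\alpha=e^{-f/z}p^s\phi_\alpha$. Derivatives are taken at fixed $s$. Modulo forms $z\,d(e^{-f/z}p^s\xi)$ with $\xi$ algebraic, we have
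$$zq_i\partial_{q_i}\varpi_{\sigma_v}\equiv-\varpi_{H_i\star\sigma_v},\qquad z^2\partial_z\varpi_{\sigma_v}\equiv\varpi_{c_1\star\sigma_v}+\ell(v)z\,\varpi_{\sigma_v}.\tag{2.1}$$
The first relation restates (F1). The second follows from it by homogeneity and Cartan's formula.

Removing the exponential factor and putting $z=0$ shows that $f$ corresponds to $c_1$, as observed in [C2]. Thus $f_q$ has isolated critical points, their Milnor numbers satisfy $\sum\mu_x=N$, and the critical values are the eigenvalues of $c_1\star$. The largest modulus $\nu(q)$ of a critical value is locally bounded in $q$.

**(F2) The positive cycle** [C2, Theorems 1.4 and 1.11, and §4]. Let $q$ and $z$ be positive. There is an open chart $(\mathbb C^*)^n\subset X$ in which $f_q$ is a Laurent polynomial with positive coefficients. We normalize $\omega$ to be $\prod dx_k/x_k$ there. Let $\gamma=\mathbb R_{>0}^n$, with the real branch of $\log p$. Its period integrals converge, and
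$$\mathcal P_\gamma=\mathcal Z_{\mathcal O}\qquad\text{for $s$ near $0$.}$$
The conventions of [C1] and [C2] are identified in [C1, Appendix D].

**(F3) The period theorem** [P, HR, H]; see [M] for the comparison of the two definitions of rapid decay homology. Regard $\mathbb C_s$ as a local system on $X$. Integration against $e^{-f/z}p^s$ gives a perfect pairing
$$H_n\big(X,\{\mathrm{Re}(f/z)\gg0\};\mathbb C_s\big)\times H^n\big(\Omega^\bullet(X),\,d-df/z+\langle s,d\log p\rangle\big)\to\mathbb C .$$
By (F1), the second space has the basis $\phi_{\sigma_v}$.

To integrate, one extends a relative cycle to a closed semialgebraic chain on which $f$ is proper and tends to infinity along a ray. On such a chain, regular functions and volumes grow polynomially in $|f|$, and $\log p$ grows at most logarithmically.

**(F4) Local Picard–Lefschetz theory** [AGV, P]. Let $x$ be a critical point of $f$, with value $c$ and Milnor ball $B_x$, and let $\eta>0$ be small. Let $D^\vartheta$ be the disc of radius $\eta/10$ about $c+\eta e^{i\vartheta}$. The Milnor lattice
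$$L_x^\vartheta=H_n\big(B_x,\,B_x\cap f^{-1}(D^\vartheta)\big)$$
is free of rank $\mu_x$. Its classes have representatives lying over the segment $c+[0,\eta]e^{i\vartheta}$.

Take a small perturbation of $f$ with nondegenerate critical points in $B_x$. Its Lefschetz thimbles $\delta_j^+$ over parallel segments, in a general direction close to $\vartheta$, form a basis of $L_x^\vartheta$. The opposite thimbles $\delta_j^-$ form a basis of $L_x^{\vartheta-\pi}$. Orient $\delta_j^-$ as the image of $\delta_j^+$ under multiplication by $-i$ in Morse coordinates. Then $\langle\delta_j^-,\delta_k^+\rangle$ is the identity matrix.

In particular, the local intersection pairing is unimodular. Rotating the direction of the first argument by $-\pi$ turns it into the Seifert form on $L_x^\vartheta$.

**(F5) Standard facts about $Y$** [KK, Gi, CIJ]. The module $K_T(Y)$ is free over $R$ on the Schubert structure sheaves. It embeds in $R^N$ by restriction to the fixed points, and $\chi$ is perfect. For constant classes $\alpha,\alpha'$ and fixed $h$,
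$$(zq_i\partial_{q_i}+H_i\star)S\alpha=0,\qquad \big(S(-z)\alpha,S(z)\alpha'\big)=(\alpha,\alpha').$$

## 3. The lattice of thimbles

Fix $q$ and $z$. Put $\theta=\arg z$ and $X_{>a}=\{\mathrm{Re}(e^{-i\theta}f)>a\}$. Let $\Bbbk$ be one of $R$, $\mathbb Z$, $\mathbb C_s$, regarded as a local system on $X$. Homology with coefficients in $R$ is the homology of $\widetilde X$.

By Verdier's theorem [V], $f$ is a locally trivial fibration outside a finite set $\Sigma\subset\mathbb C$ containing the critical values. We allow $\Sigma$ to contain other points. Call a direction $\vartheta$ *generic* if no line in that direction contains two points of $\Sigma$.

Take a generic $\vartheta$ with $|\vartheta-\theta|<\pi/2$. For $c\in\Sigma$, let $D_c$ be a small disc about $c$, and let $c'$ be the point where the ray $c+e^{i\vartheta}\mathbb R_{\ge0}$ leaves it. Put $V(c)=H_n(f^{-1}D_c,f^{-1}c';\Bbbk)$. For $-\infty\le a<b$,
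$$H_n(X_{>a},X_{>b};\Bbbk)=\bigoplus_{a<\mathrm{Re}(e^{-i\theta}c)\le b}V(c).\tag{3.1}$$
For $b\gg0$, this follows in every degree by retracting the half-plane onto the discs, the rays and the far half-plane, and applying excision. The general case follows from the exact sequence of the triple $(X_{>a},X_{>b},X_{>b'})$ with $b'\gg0$, whose first map is an inclusion of summands.

In particular, for large $\rho$,
$$H_n(X,X_{>\rho};\Bbbk)=H_n(X_{>-\rho},X_{>\rho};\Bbbk).\tag{3.2}$$
Take relative cycles as on the right side of (3.2), one for $z$ and one for $-z$. Each is disjoint from the boundary of the other, so their intersection number is defined. This gives $\langle\ ,\ \rangle$. It is antilinear in the first argument, linear in the second, and satisfies
$$\langle b,a\rangle=(-1)^n\,\overline{\langle a,b\rangle}.\tag{3.3}$$

Fix a lift of each $B_x$ to $\widetilde X$. Extending local cycles along their rays gives maps $L_x^\vartheta\otimes\Bbbk\to V(f(x))$. We call the resulting cycles *thimbles in direction $\vartheta$*.

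**Proposition 3.1.**

1. *For $\rho\gg0$, the map $\bigoplus_xL_x^\vartheta\otimes\Bbbk\to H_n(X,X_{>\rho};\Bbbk)$ is an isomorphism, and the intersection pairing is perfect.*
2. *Every $\rho>\nu(q)$ gives the same group, on either side of (3.2).*
3. *The $\Lambda(q,z)$ form a local system with flat pairing. Its flat sections are locally represented by fixed compact relative cycles.*

*Proof.* (1) For $\rho\gg0$, $X_{>\rho}$ retracts to a smooth fibre of $f$. Both $X$ and this fibre are affine. By the Andreotti–Frankel theorem, $(X,X_{>\rho})$ is homotopy equivalent to a finite CW pair of dimension at most $n$. Its $n$-th homology is therefore the kernel of a map of finite free $\Bbbk$-modules, and so is torsion-free.

By (F3), this kernel has rank $N$ for $\Bbbk=\mathbb C_s$, hence also for $\Bbbk=\mathbb Z$. For $\Bbbk=R$ its rank is at most $N$, because specialization can only increase the rank of a kernel.

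Rays in directions $\vartheta$ and $\vartheta-\pi$ from different points of $\Sigma$ are disjoint. Rays from the same point meet only there. So the intersection matrix of the two sets of thimbles is the direct sum of the local matrices, and it is unimodular by (F4). The thimbles therefore span a free direct summand of rank $\sum\mu_x=N$. A complement is torsion-free of rank zero, so it vanishes.

(2) By (1), $V(c)=0$ unless $c$ is a critical value. Now apply (3.1).

(3) Fix $(q_0,z_0)$, and take $\rho>\nu(q)$ for all $q$ near $q_0$. Represent bases of $\Lambda(q_0,\pm z_0)$ by compact relative cycles as on the right side of (3.2). The conditions on these chains are open. By (2), the same chains define classes in $\Lambda(q,\pm z)$ for nearby $(q,z)$. Their intersection matrix is unchanged and invertible, so they are still bases. Homologies between representatives are compact and also persist nearby. Hence these local trivializations are compatible. ∎

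## 4. Two framings of the quantum differential equation

Put $y_v=(\sigma_v,y)$. Let $\mathrm{Sol}_s$ be the space of holomorphic solutions on $\mathcal M$ of
$$zq_i\partial_{q_i}y_v=-(H_i\star\sigma_v,y),\qquad z^2\partial_zy_v=(c_1\star\sigma_v,y)+\ell(v)z\,y_v .\tag{4.1}$$
The coefficients on the right are polynomial in $q$, $s$ and $z$. Put $\kappa=[\det TY]\in K_T(Y)$, and let
$$\mathfrak t^\circ=\{s\in\mathfrak t:\ \beta(s)\notin\mathbb Z\setminus\{0\}\text{ for every root }\beta\}.$$
This set is open and connected, and it contains $0$.

**Proposition 4.1.** *The section $\mathcal Z_E$ is holomorphic on $\mathfrak t^\circ\times\mathcal M$. For each $s\in\mathfrak t^\circ$, the map $\mathcal Z:K_T(Y)\otimes_R\mathbb C_s\to\mathrm{Sol}_s$ is an isomorphism. Moreover,*
$$\mathcal Z_E(s,e^{2\pi i}z)=\mathcal Z_{\kappa E}(s,z),\tag{4.2}$$
$$\big(\mathcal Z_E(-s,e^{-\pi i}z),\ \mathcal Z_{E'}(s,z)\big)=(-2\pi iz)^n\,\chi(E,E')\quad\text{in }\mathbb C_s.\tag{4.3}$$

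*Proof.* On a $T$-fixed component of $\overline M_{0,2}(Y,d)$, the class $\psi_1$ is a nilpotent class plus a weight. The weight is $0$ or $\beta/m$, with $\beta$ a root and $m\ge1$. By localization, $\psi_1$ satisfies a monic polynomial with these roots, modulo classes that integrate to zero.

Hence the coefficient $S_d$ of $q^d$ in the first factor of $S$ has only denominators $z$ and $z(1+\beta(s)/m)$. These do not vanish on $\mathfrak t^\circ\times\mathcal M$. Summing the differential equations for $S$ over $i$ gives, for large $|d|$,
$$\|S_d\|\le \frac{\text{const}}{|d|}\,\max_e\|S_{d-e}\| .$$
Here $e$ runs over a fixed finite set of nonzero effective classes, and the estimate is locally uniform in $(s,z)$. So the series converges for all $q$. By (F5), $S$ is invertible.

The eigenvalues of the $\delta_j/z$ are numbers $\beta(s)$. So $z^{c_1/z}\prod\Gamma(1+\delta_j/z)$ is holomorphic and invertible on $\mathfrak t^\circ\times\mathcal M$. The map $\mathrm{Ch}$ is holomorphic, and it is triangular in the Schubert bases. Its diagonal entries are products of factors
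$$\frac{1-e^{-2\pi i\beta(s)}}{z\,\beta(s)},$$
which do not vanish on $\mathfrak t^\circ$.

The first equation in (4.1) follows from (F5). The second follows from the first, because $(\sigma_v,\mathcal Z_E)$ is homogeneous of weight $\ell(v)$. Thus $\mathcal Z$ is a fundamental solution.

Only the factor $z^{c_1/z}$ is multivalued in $z$, and this gives (4.2). By (F5) and localization, the left side of (4.3) is
$$(-z)^n\sum_{w\in Y^T}\overline{E_w}\,E'_w\prod_{\beta\in T_wY}\frac{e^{\pi i\beta(s)}\,\Gamma(1-\beta(s))\,\Gamma(1+\beta(s))}{\beta(s)} .$$
Each factor in the product equals $2\pi i/(1-e^{-2\pi i\beta(s)})$. The fixed point formula for $\chi$ now gives (4.3). ∎

It follows that (4.1) is integrable for $s\in\mathfrak t^\circ$, and hence for all $s$ by continuity.

A noncompact cycle that has rapid decay for one $q$ need not have it for nearby $q$. So flatness of the periods requires an argument.

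**Proposition 4.2.** *For $a\in\Lambda$, the period $\mathcal P_a$ is holomorphic on $\mathfrak t\times\mathcal M$ and solves (4.1). For every $s$, the map $\mathcal P:\Lambda\otimes_R\mathbb C_s\to\mathrm{Sol}_s$ is an isomorphism.*

*Proof.* Let $(q,s)$ vary in a small neighbourhood, and let $z$ vary in a thin bounded sector. Write the $z$-equation as $z^2\partial_zy=Ay$, with $\|A\|\le m_0$ on this region. By Grönwall's inequality, a nonzero solution satisfies $|y|\ge\text{const}\cdot e^{-m_0/|z|}$ along each ray. Choose $\rho>\max(m_0,\nu(q))$. Then:

$(*)$ A solution of the $z$-equation that is $O(|z|^{-1}e^{-\rho/|z|})$ along a ray is zero.

After shrinking the neighbourhood and narrowing the sector, represent $a$ by a fixed compact chain $\Delta$ with boundary in $X_{>\rho}$. Put $y^\Delta_v=\int_\Delta\varpi_{\sigma_v}$. By (2.1) and Stokes' theorem, $y^\Delta$ satisfies (4.1) with errors $O(e^{-\rho/|z|})$.

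Correct the error in the $z$-equation by variation of constants, integrating radially from $z=0$. The correction is bounded by a constant times
$$\int_0^{|z|}e^{m_0(1/x-1/|z|)}\,e^{-\rho/x}\,\frac{dx}{x^2}=\frac{e^{-\rho/|z|}}{\rho-m_0}.$$
We obtain an exact solution $y=y^\Delta+O(e^{-\rho/|z|})$ of the $z$-equation, holomorphic in $(q,s,z)$.

Consider the defect of $y$ in a $q_i$-equation, divided by $z$. By integrability it solves the $z$-equation. By Cauchy's estimates it is $O(|z|^{-1}e^{-\rho/|z|})$, so it vanishes by $(*)$. Thus $y$ solves (4.1).

For fixed $(q,s)$, the true period $\mathcal P_a$ solves the $z$-equation by (2.1). It differs from $y^\Delta$ by an integral over a chain in $X_{>\rho}$, which is $O(e^{-\rho/|z|})$. Hence $\mathcal P_a=y$ by $(*)$.

The last assertion follows from (F3) and Proposition 3.1(1). ∎

## 5. Proof of Theorem A

Proposition 3.1 gives the first sentence of Theorem A. Uniqueness of $\iota$ follows from Proposition 4.2.

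Define the monodromy $M:\Lambda\to\Lambda$ by $(Ma)(z)=a(e^{2\pi i}z)$. Flatness of the pairing and (3.3) give
$$[Ma,Mb)=[a,b),\qquad [b,a)=(-1)^n\,\overline{[a,M^{-1}b)}.\tag{5.1}$$
The Euler form satisfies the same identities with $\kappa$ in place of $M$. For $\chi$, the second identity is Serre duality.

**Lemma 5.1.** *The positive cycle defines a class $\gamma\in\Lambda$, and $[\gamma,\gamma)=1$.*

*Proof.* Fix a positive $q$. For $u\in\mathbb R^n$, write
$$\varphi(u)=f(e^u)=\sum_m a_me^{\langle m,u\rangle},\qquad a_m>0 .$$
The origin lies in the interior of the Newton polytope. Otherwise $\varphi$ would be bounded on a half-infinite tube, and $\int e^{-\varphi}du$ would diverge, contrary to (F2). So $\log\varphi(u)\ge k|u|-k'$ for some $k>0$. In particular $f$ is proper on $\gamma$, and $\gamma$ defines a class.

Put $v(u)=u/\sqrt{1+|u|^2}$. Since $\log\varphi$ is convex,
$$\langle\nabla\log\varphi(u),u\rangle\ge\log\varphi(u)-\log\varphi(0).$$
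Thus $\langle\nabla\log\varphi,v\rangle\ge k/2$ for large $|u|$. Let $\gamma_t=\{e^{u+itv(u)}:u\in\mathbb R^n\}$. On $\gamma_t$ we have, uniformly in $u$,
$$f=\varphi(u)\big(1+it\,\langle\nabla\log\varphi,v\rangle+O(t^2)\big).$$
Fix a small $\varepsilon>0$. At infinity, $\mathrm{Re}f\to+\infty$ on $\gamma_t$, uniformly for $|t|\le\varepsilon$, and $\pm\mathrm{Im}f\to+\infty$ on $\gamma_{\pm\varepsilon}$. Hence $\gamma_{\pm\varepsilon}$ represents $\gamma$ for $\pm\arg z\in[0,\pi/2]$. Therefore
$$[\gamma,\gamma)=\langle\gamma_{-\varepsilon},\gamma_{\varepsilon}\rangle .$$
These two cycles meet in $X$ only at $u=0$, where their lifts agree. Their tangent spaces there are $(1\mp i\varepsilon)\mathbb R^n$. They remain transverse as the first is rotated clockwise to $-i$ times the second. By the normalization in (F4), the pairing is $1$. ∎

**Step 1: definition of $\iota$ over the fraction field.** By (F2), analytic continuation and (4.2),
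$$\mathcal P_{M^k\gamma}=\mathcal Z_{\kappa^k}\qquad(k\in\mathbb Z,\ s\in\mathfrak t^\circ).$$
The restrictions of $\kappa$ to the fixed points are $e^{w\lambda_0}$, for $w\in W/W_P$. Up to sign, $\lambda_0$ is the sum of the positive roots outside the Levi subgroup. Its stabilizer is exactly $W_P$, so these $N$ monomials are distinct.

By the Vandermonde determinant, $1,\kappa,\dots,\kappa^{N-1}$ is a basis of $K_T(Y)\otimes_R\operatorname{Frac}R$. Define $\iota$ over $\operatorname{Frac}R$ by $\iota(\kappa^k)=M^k\gamma$ for $0\le k<N$. Then $\mathcal P\circ\iota=\mathcal Z$ for general $s$. By (4.2), this implies $\iota\kappa=M\iota$.

**Step 2: there are no zeros or poles over $\mathbb C$.** In $R$-bases, $\iota$ is a matrix of rational functions on $T=\operatorname{Spec}\mathbb C[Q]$. Its pullback under $s\mapsto\exp(2\pi is)$ is $\mathcal P^{-1}\mathcal Z$. By Propositions 4.1 and 4.2, this pullback is holomorphic and invertible on $\mathfrak t^\circ$.

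We claim that the image of $\mathfrak t^\circ$ meets every irreducible divisor of $T$. Every root $\beta$ is primitive in $Q$; this is why we use the adjoint torus. So $\{e^\beta=1\}$ is connected and is the image of $\ker\beta$. A general point of $\ker\beta$ lies in $\mathfrak t^\circ$. Any other irreducible divisor contains a point where all $e^\beta\ne1$, and every preimage of that point lies in $\mathfrak t^\circ$.

Thus neither the entries of $\iota$ nor $1/\det\iota$ has a polar divisor. Hence $\iota\in GL_N(\mathbb C[Q])$. Since $\iota$ is defined over $\operatorname{Frac}R$, its entries lie in $\mathbb Q[Q]$.

**Step 3: there are no integer denominators.** Let $\ell$ be a prime number. The Vandermonde determinant $\prod(e^{w\lambda_0}-e^{w'\lambda_0})$ is nonzero in the domain $\mathbb F_\ell[Q]$. It is therefore a unit in the localization $R_{(\ell)}$.

So $1,\kappa,\dots,\kappa^{N-1}$ span $R_{(\ell)}^N$, which contains $K_T(Y)$. Their images under $\iota$ lie in $\Lambda$. Thus the entries of $\iota$ lie in $R_{(\ell)}$ for every $\ell$. Together with Step 2, this shows that they lie in $R$.

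**Step 4: $\iota$ is an isometry.** By Step 2 and Proposition 3.1, the form $[\iota E,\iota E')$ is perfect on $K_T(Y)\otimes\mathbb C$. So is $\chi$. Hence
$$[\iota E,\iota E')=\chi(E,cE')$$
for a $\mathbb C[Q]$-linear automorphism $c$.

By the first identity in (5.1), $c$ commutes with $\kappa$. Since $\kappa$ has distinct eigenvalues, $c$ is diagonal in the fixed point basis. It is therefore multiplication by a unit of $K_T(Y)\otimes\mathbb C$. Each restriction $c_w$ is then a unit of $\mathbb C[Q]$, that is, a scalar times a monomial.

The second identity in (5.1), compared with Serre duality, gives $c_w=\overline{c_w}$. Here the bar is extended $\mathbb C$-linearly. So each $c_w$ is a scalar. Evaluating at the identity of $T$ shows that this scalar is the rank of $c$, which is independent of $w$. Finally, Lemma 5.1 gives
$$c=c\,\chi(\mathcal O,\mathcal O)=[\gamma,\gamma)=1 .$$

**Step 5: $\iota$ is surjective.** Both forms are perfect over $R$, so $\overline{\det\iota}\cdot\det\iota$ is a unit of $R$. Hence $\iota$ is an isomorphism. The non-equivariant statement follows by applying $-\otimes_R\mathbb Z$ and Proposition 3.1(1). ∎

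## 6. Proofs of Theorems B and C

Fix $q$ and a generic direction $\vartheta$. Fix dual bases of thimbles $\Delta_k^+$ and $\Delta_k^-$ in directions $\vartheta$ and $\vartheta-\pi$, represented by semialgebraic chains over the rays.

By Theorem A and (4.3), the vectors $\mathcal P_{\Delta_k^-}(-s,-z)$ and $(-2\pi iz)^{-n}\mathcal P_{\Delta_k^+}(s,z)$ are dual bases for the Poincaré pairing. By continuity, this holds for every $s$. With $F=f-\langle h,\log p\rangle$, we obtain the exact identity
$$(\alpha,\alpha')=(-2\pi iz)^{-n}\sum_k\int_{\Delta_k^+}e^{-F/z}\phi_\alpha(z)\int_{\Delta_k^-}e^{F/z}\phi_{\alpha'}(-z).\tag{6.1}$$

The next lemma is Pham's argument [P]. In it, the chains may be complete, or truncated anywhere beyond their local parts.

**Lemma 6.1.** *Let $F$ be any function holomorphic near the chains $\Delta_k^\pm$ and the Milnor balls, with $|F-f|\le\varepsilon(1+|f|)$ there. Suppose that $\varepsilon$ is small and that the critical points $x_1,\dots,x_N$ of $F$ in the balls are nondegenerate.*

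*Then, after an integral change of dual bases, $\int_{\Delta_j^\pm}e^{-F/z}\phi_\alpha(z)$ has the stationary phase expansion at $x_j$. This holds as $z\to0$ with $|\arg z-\vartheta|\le\pi/3$ for $\Delta_j^+$, and with $|\arg z-\vartheta+\pi|\le\pi/3$ for $\Delta_j^-$. The same series $A_{x_j}$ occurs in both cases. The expansions are locally uniform in holomorphic families of such $F$.*

*Proof.* We treat $\Delta_j^+$; the other case is the same. Let $x_j\in B_x$ and $c=f(x)$. By (F4), we can change bases in each $L_x^\vartheta$ so that the local part of $\Delta_j^+$ is the Lefschetz thimble of $F$ at $x_j$. This holds up to a boundary and a chain over $D^\vartheta$. The opposite thimbles then give the dual basis.

On the chain over $D^\vartheta$, and on the nonlocal part of $\Delta_j^+$, we have $|f-c|\ge\eta/2$. For small $\varepsilon$ we also have
$$\mathrm{Re}\,\frac{F-F(x_j)}{z}\ \ge\ \frac{|f-c|}{4|z|}$$
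there. These parts are therefore exponentially smaller than the main term.

Laplace's method on the Lefschetz thimble gives the expansion, locally uniformly in parameters. The orientations in (F4) make the two series agree. ∎

*Proof of Theorem B.* Fix $q$. By (F1), the critical scheme of $F$ is finite and flat of degree $N$ over the $h$-space. Equivariant quantum cohomology is semisimple for $q=0$ and general $h$. By openness and homogeneity, it is semisimple for our $q$ and general $h$. So the set of $h$ for which $F$ is Morse is nonempty and Zariski open.

Each coefficient of the asserted identity is holomorphic on this connected set. It therefore suffices to treat small $h$. For small $h$, all $N$ critical points lie in the Milnor balls. Lemma 6.1 applies, because $\log p$ grows at most logarithmically on the chains. Substitute its expansions into (6.1). The exponentials cancel, and
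$$(2\pi z)^{n/2}(2\pi e^{-\pi i}z)^{n/2}=(-2\pi iz)^n .$$
This proves the first formula. The second is its constant term. ∎

*Proof of Theorem C.* Take generic directions $\vartheta$ and $\vartheta'$ close to $\theta$. By admissibility, rays in directions $\vartheta'$ and $\vartheta-\pi$ from distinct critical values are disjoint. So the intersection numbers of a thimble in direction $\vartheta'$ with the thimbles in direction $\vartheta-\pi$ are local, and do not depend on $\vartheta'$.

Since the pairing is perfect, the class of the thimble does not depend on $\vartheta'$. Let $K_x$ be the preimage under $\iota$ of the lattice of thimbles from $x$. Proposition 3.1 gives $K(Y)=\bigoplus K_x$.

To compute $[a,b)$, evaluate $a$ at phase $\theta-\pi/2$ and $b$ at phase $\theta+\pi/2$. Represent them by thimbles in generic directions $\theta-2\varepsilon$ and $\theta+2\varepsilon$, respectively.

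In the situation of (2), either the two rays are disjoint, or they meet only at a common endpoint. Over that endpoint the chains lie in different Milnor balls. This proves (2). If both thimbles come from $x$, their intersection number is computed inside $B_x$ and is the Seifert form. This proves (1).

On a thimble from $x$ in direction $\vartheta'$, we have $f-f(x)\in e^{i\vartheta'}\mathbb R_{\ge0}$. So its period, multiplied by $e^{f(x)/z}$, is bounded as $z\to0$ in closed subsectors of $|\arg z-\vartheta'|<\pi/2$. Taking $\vartheta'=\theta\pm2\varepsilon$ proves (3). ∎

## 7. Proof of Theorem D

Set $s=h=0$. The big mirror theorem is formal, and oscillatory integrals of the unfolded potential need not converge. We therefore compare the big quantum connection with truncated integrals. Iritani [I2] carries out a related passage from formal to analytic mirror symmetry for toric stacks.

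### 7.1. The formal input

**(F6)** The big quantum product converges for small $q$ and $\tau$ [LLYZ, Theorem 1.2]. Let
$$F_t=f_{qe^t}+\sum_{j>r}t_jg_j,\qquad t\in\mathbb C^N,$$
be the unfolding of [HLYZZ], where $qe^t=(q_ie^{t_i})_{i\le r}$ and the $g_j$ are regular functions. Its $t$-derivatives at $0$ form a basis of the Jacobi ring.

Over the field $\mathbb C(q)$, there is a formal coordinate change $\tau=\tau(t)$ with $\tau(0)=0$, and an isomorphism $\Phi^{\rm big}$ from the Brieskorn lattice of $F_t$ to the pullback of the big quantum $D$-module. Both modules are completed in $(t,\hbar)$. The isomorphism respects the connections in $t$ and extends $\Phi$. This is [HLYZZ, Theorems 4.35 and 4.38]; see also [LLYZ, §4.1].

We restate this with matrices. Regard solutions as column vectors $(y_v)$, and extend them in $\tau$ by
$$z\partial_{\tau_u}y_v=-(\sigma_u\star_\tau\sigma_v,y).$$
This defines $\mathcal Z_E(\tau,z)$. By flatness of the quantum connection and of its pairing, (4.3) remains valid, and
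$$z^2\partial_zy=\big(\mathcal E\star_\tau+O(z)\big)y,\tag{7.1}$$
where $\mathcal E$ is the Euler field.

Write $y(\tau,z)=U(\tau,z)y(0,z)$. The matrix $U$ is holomorphic and invertible for $z\in\mathbb P^1\setminus\{0\}$, and $U(\tau,\infty)=1$. Its Taylor coefficients in $\tau$ are polynomials in $1/z$. In the row of the unit class, the coefficient of $1/z$ is $-\tau$.

Expand in $t$ and reduce in the small Brieskorn module:
$$\big[e^{-(F_t-f)/z}\phi_{\sigma_v}\big]=\sum_u\widehat J_{vu}(t,z)\,[\phi_{\sigma_u}].$$
The Taylor coefficients of $\widehat J$ are Laurent polynomials in $z$. Multiplication by $e^{-(F_t-f)/z}$ is the horizontal trivialization of the Gauss–Manin connection that is the identity at $t=0$. The matrix $U$ is the corresponding trivialization on the A-side. Such a trivialization is unique, so (F6) gives
$$\widehat J(t,z)=C(t,z)\,U(\tau(t),z),\tag{7.2}$$
where $C$ is the matrix of $\Phi^{\rm big}$. The Taylor coefficients of $C$ in $t$ are both power series and Laurent polynomials in $z$. So they are polynomials.

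Only countably many rational functions of $q$ occur in (7.2). Fix a small, very general $q$ at which they can all be specialized.

### 7.2. Truncated integrals

Put $\nu=\nu(q)$ and $\rho=3\nu+4$. Choose $\vartheta$ so that the directions $\vartheta_a=\vartheta-a\pi/2$, for $a=0,1,2,3$, are generic. The sectors $\mathcal S_a=\{|\arg z-\vartheta_a|\le\pi/3\}$ cover $\mathbb C^*$.

For each $a$, choose a basis of thimbles in direction $\vartheta_a$, and let $\mathcal P_a(z)$ be its period matrix. Truncate these thimbles so far out that their boundaries lie in $X_{>\rho}$ for every phase in $\mathcal S_a$. Let $\Pi_a(t,z)$ be the matrix of integrals of $e^{-F_t/z}\phi_{\sigma_v}$ over the truncated chains. It is holomorphic in $t$ and $z$.

**Lemma 7.1.** *Uniformly for small $t$ and for $z\to0$ in $\mathcal S_a$, the matrices $\mathcal P_a^{\pm1}$ and $\Pi_a^{\pm1}$ are $O(e^{(\nu+1)/|z|})$.*

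*Proof.* The integrands show that $\mathcal P_a$ and $\Pi_a$ are $O(e^{(\nu+1/2)/|z|})$. The bound for $\mathcal P_a^{-1}$ then follows from (6.1).

Let $\Pi_a^-$ be the matrix formed in the same way from the dual thimbles in the opposite direction, and put
$$\mathcal K(t,z)=(-2\pi iz)^{-n}\,\Pi_a(t,z)\,\Pi_a^-(t,-z)^{\mathsf T}.$$
The unfolding is versal for the collection of all critical points of $f$. So, outside a proper analytic subset of a small $t$-ball, $F_t$ is Morse in the Milnor balls, with distinct critical values.

Off that subset, Lemma 6.1 shows that $\mathcal K(t,z)$ converges locally uniformly as $z\to0$. By the maximum principle in $t$, it converges locally uniformly on the whole ball. At $t=0$ the limit is the Poincaré matrix, by (6.1). So $\mathcal K^{-1}$ is bounded for small $t$ and $z$. This gives the bound for $\Pi_a^{-1}$. ∎

Put $J_a=\Pi_a\mathcal P_a^{-1}$. On an overlap $\mathcal S_a\cap\mathcal S_b$, the two bases of chains differ by an integer matrix, up to boundaries and compact chains in $X_{>\rho}$. By compactness of the range of phases, finitely many such chains suffice. On them, $e^{-F_t/z}=O(e^{-\rho/|z|})$ for small $t$. Lemma 7.1 now gives
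$$(J_b-J_a)\,J_a^{-1}=O(e^{-1/|z|}).\tag{7.3}$$
Each Taylor coefficient of $\Pi_a$ in $t$ is a truncated period integral for $f$. Hence, coefficient by coefficient in $t$,
$$J_a=\widehat J+O(e^{-1/|z|}).\tag{7.4}$$

**Proposition 7.2.** *The series $\tau(t)$ converges near $0$. For small $t$ there is an invertible matrix $\Xi_0(t)$ such that, for every $a$,*
$$U(\tau(t),z)\,\mathcal P_a(z)=\big(\Xi_0(t)+o(1)\big)\,\Pi_a(t,z)\qquad(z\to0\text{ in }\mathcal S_a).$$

*Proof.* Patch the $J_a$ together by a partition of unity in $\arg z$. On an annulus $r_0\le|z|\le2r_0$, interpolate between the result and the identity matrix. This gives a smooth matrix function $J(t,z)$ on $\mathbb C^*$. It is holomorphic in $t$ and equals $1$ for $|z|\ge2r_0$.

Choose $r_0$ small, and then $t$ small. Then $J$ is invertible, and $\Omega=(\partial_{\bar z}J)J^{-1}$ has norm at most $1$. For $|z|\le r_0$ this follows from (7.3). On the annulus it follows from (7.4) at $t=0$, where $\widehat J=1$, and from continuity in $t$.

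Since $\Omega$ is supported in a small disc, a Neumann series solves the convolution equation
$$\Xi=1-\frac1{\pi z}*(\Xi\,\Omega).$$
The solution $\Xi(t,z)$ is continuous on $\mathbb P^1$, holomorphic in $t$, close to $1$, and equal to $1$ at $z=\infty$. It satisfies $\partial_{\bar z}\Xi=-\Xi\,\Omega$. So $\Xi J$ is holomorphic on $\mathbb P^1\setminus\{0\}$.

Consider $\Xi J\,U(\tau(t),z)^{-1}$ as a formal series in $t$. Its coefficients are holomorphic on $\mathbb P^1\setminus\{0\}$. By (7.2) and (7.4), they are bounded near $z=0$. By Liouville's theorem, the series equals its value $1$ at $z=\infty$. Thus
$$\Xi J=U(\tau(t),z).$$
The coefficient of $1/z$ shows that $\tau(t)$ converges, so this identity holds analytically.

Finally, (7.3) gives $J\mathcal P_a=\big(1+O(e^{-1/|z|})\big)\Pi_a$. Take $\Xi_0(t)=\Xi(t,0)$. ∎

### 7.3. End of the proof

Fix a small $t$ for which $F_t$ is Morse in the Milnor balls, with distinct critical values $u_j$. Put $\tau=\tau(t)$. Choose $\theta$ close to $\vartheta-\pi/2$ so that the numbers $\mathrm{Im}(e^{-i\theta}u_j)$ are distinct, and list them in decreasing order.

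Apply Lemma 6.1, Proposition 7.2 and Theorem A on $\mathcal S_0$ and $\mathcal S_2$. We obtain two $\mathbb Z$-bases $E_j^+$ and $E_j^-$ of $K(Y)$ with $\chi(E_j^-,E_k^+)=\delta_{jk}$. We also obtain vectors $\Psi_j$ such that
$$(2\pi z)^{-n/2}e^{u_j/z}\,\mathcal Z_{E_j^\pm}(\tau,z)\longrightarrow\Psi_j\qquad\big(z\to0,\ \arg z=\theta\pm\pi/2\big).\tag{7.5}$$
The limit is the same for both signs.

By (4.3), $(\Psi_j,\Psi_j)=1$. Let $w(z)$ be the left side of (7.5). By (7.1),
$$z^2w'(z)\longrightarrow(\mathcal E\star_\tau-u_j)\Psi_j .$$
This limit must vanish, because $w$ is bounded. So $\mathcal E\star_\tau$ has the $N$ distinct eigenvalues $u_j$. Hence $\tau$ is semisimple, $\theta$ is admissible, and the $\Psi_j$ are the normalized idempotents.

By [GGI, Proposition 2.5.1], there is a basis of solutions $\mathsf y_j$ with the asymptotics (7.5) on a whole sector $|\arg z-\theta|<\pi/2+\varepsilon$. Comparing exponential rates on the two rays gives
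$$\mathcal Z_{E_j^+}\in \mathsf y_j+\sum_{k<j}\mathbb C\,\mathsf y_k,\qquad \mathcal Z_{E_j^-}\in \mathsf y_j+\sum_{k>j}\mathbb C\,\mathsf y_k .$$
So the integer matrix expressing $E^+$ in terms of $E^-$ is the product of a lower and an upper unitriangular matrix. All pivots in its Gaussian elimination equal $1$, so both factors are integral. Therefore $\mathsf y_j=\mathcal Z_{E_j}$ for a $\mathbb Z$-basis $E_j$ of $K(Y)$.

The triangular relations and $\chi(E_j^-,E_k^+)=\delta_{jk}$ give $\chi(E_j,E_j)=1$, and $\chi(E_j,E_k)=0$ for $j>k$. This Gram matrix is the Stokes matrix, by (4.3) and [GGI, Proposition 2.6.4].

This proves Theorem D at one semisimple point and one phase. The semisimple locus is connected. Changing the point or the admissible phase changes the asymptotic basis only by signs, reordering and mutations [GGI, §4]. These operations preserve integral bases, so the theorem holds in general. ∎
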